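\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,mathrsfs,mathtools}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Le}{\mathscr L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Semipositive Bergman kernel in any dimension]{Bergman kernel asymptotics of semipositive line bundles in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the leading asymptotic of the Bergman kernel on high tensor powers of a semipositive line bundle at every point of finite type, in every dimension. It has the form $Ck^{c}(\log k)^{-m}$, where $c$ is a log canonical threshold attached to the curvature. Without the finite type hypothesis, the growth exponent still exists on the ample locus and is rational. At points with a quasi-homogeneous model of finite type we obtain a complete expansion, which on a Riemann surface is that of Marinescu and Savale. The proof uses a resolution of singularities of the weight in place of a spectral gap.
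\end{abstract}
\maketitle

\section{Introduction}

In \cite{MS} Marinescu and Savale proved an on-diagonal expansion for the Bergman kernel of the powers $L^k$ of a semipositive line bundle on a Riemann surface. Where the curvature vanishes to order $r-2$, the kernel grows like $k^{2/r}$. For positive bundles in dimension $n$ the order is $k^n$, by the work of Tian, Catlin and Zelditch \cite{Tian,Cat99,Zel}.

The semipositive case in higher dimension is \cite[Problem 4.8]{MM}. It is left open in \cite{MS}, whose proof rests on a spectral gap that fails in general \cite{Don}. Chiang \cite{Chi} has recently treated degenerate points at which the model weight splits in a particular way. In this article we determine the leading asymptotic at all points of finite type, with no assumption on the shape of the degeneracy.

\subsection{Statement of the main results}

Let $Y$ be a connected compact complex manifold of dimension $n$ with a smooth volume form. Let $(L,h^L)$ and $(F,h^F)$ be a holomorphic line bundle and a holomorphic vector bundle with smooth Hermitian metrics, and assume that $iR^L\ge0$. We write $\Pi_k(y,y)\in\operatorname{End}(F_y)$ for the Bergman kernel of $H^0(Y;F\otimes L^k)$ on the diagonal.

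For an arc at $y$, that is, a nonconstant holomorphic germ $\gamma:(\C,0)\to(Y,y)$, put
\[
\nu(\gamma)\coloneqq 1+\tfrac12\ord_0\gamma^*R^L\in\mathbb N\cup\{\infty\}.
\]
The point $y$ is of \emph{finite type} if $\nu(\gamma)\le\mathfrak t\ord\gamma$ for some $\mathfrak t$ and all $\gamma$. This is D'Angelo's condition for the unit circle bundle.

Now let $E$ be a prime divisor lying over $y$ in a smooth modification of a neighborhood of $y$. Let $A(E)$ be one plus the order of the Jacobian along $E$, and let $\nu(E)$ be the least value of $\nu$ on the images of arcs transverse to $E$. The \emph{threshold} of the curvature at $y$ is
\begin{equation}\label{e:c}
c_y\coloneqq\inf_E\frac{A(E)}{\nu(E)}\in[0,n].
\end{equation}
At a point of finite type, Proposition \ref{p:res} below gives a log resolution with a divisor $D=\sum\alpha_iE_i$ such that $\nu(\gamma)=\ord_\gamma D$ for every arc. Then $c_y=\min_iA(E_i)/\alpha_i$. We define $m_y+1$ to be the largest number of components attaining this minimum that pass through one point. Thus $0\le m_y\le n-1$. On a Riemann surface $c_y=2/r$ and $m_y=0$.

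Our main theorem is the following.

\begin{thm}\label{t:main}
Let $(L,h^L)$ be a semipositive line bundle and $(F,h^F)$ a Hermitian holomorphic vector bundle on a compact complex manifold $Y$. At every point $y$ of finite type there is a constant $C_y>0$ such that
\[
\Pi_k(y,y)=\frac{k^{c_y}}{(\log k)^{m_y}}\,\big[C_y\operatorname{Id}+o(1)\big],\qquad k\to\infty.
\]
\end{thm}

Away from $y$ only semipositivity is assumed. Every value of $m_y$ between $0$ and $n-1$ occurs; see Example \ref{ex}.

The exponent survives at points of infinite type. Recall that $y$ lies in the \emph{ample locus} if $L$ has a metric with analytic singularities, smooth near $y$, whose curvature dominates a Hermitian form on $Y$. If $L$ is ample, every point does.

\begin{thm}\label{t:exp}
Let $L$ and $F$ be as above, and let $y$ be any point of the ample locus. Then $c_y$ is rational, and for every $\varepsilon>0$ and all large $k$,
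\[
k^{c_y-\varepsilon}\operatorname{Id}\le\Pi_k(y,y)\le k^{c_y+\varepsilon}\operatorname{Id}.
\]
\end{thm}

Some global hypothesis is needed here, since the powers of a flat line bundle of infinite order have no nonzero sections.

Finally, give the coordinates $z_j$ at $y$ positive integer weights $w_j$. Suppose that in some frame $e$ the function $\varphi=-\log|e|^2$ has Taylor series $\phi_0+(\text{terms of weight}>d)$, where $\phi_0$ has weight $d$ and no pluriharmonic terms. We call $\phi_0$ a \emph{quasi-homogeneous model of finite type} if it is not harmonic along any of the curves $t\mapsto(a_1t^{w_1},\dots,a_nt^{w_n})$, $a\ne0$.

\begin{thm}\label{t:full}
Let $L$ and $F$ be as above, and suppose that $y$ has a quasi-homogeneous model of finite type. Then there is a complete expansion
\[
\Pi_k(y,y)\sim k^{2(w_1+\dots+w_n)/d}\sum_{j=0}^\infty b_j\,k^{-2j/d},\qquad b_j\in\operatorname{End}(F_y).
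\]
Here $b_0$ is a positive multiple of the identity, namely the Bergman kernel at the origin of the weight $e^{-\phi_0}$ on $\C^n$, with the volume form frozen at $y$.
\end{thm}

For $n=1$ this is \cite[Theorem 3]{MS}. All three theorems are pointwise in $y$. At a general point of finite type we obtain neither the lower order terms nor a formula for $C_y$.

\subsection{Background and commentary}

Expansions on the set where the curvature is positive are proved in \cite{Ber,HM}. At degenerate points in higher dimension, Cho, Kamimoto and Nose \cite{CKN} treated torus invariant models.

The closest work is that of Chiang \cite{Chi}. He considers points of the ample locus at which a weighted truncation of $\varphi$ equals $\sum_jP_j(z_j)+Q$, with $P_j\neq0$ homogeneous and $Q$ plurisubharmonic. When this model is quasi-homogeneous he proves a complete expansion. For certain other models he compares the leading term with the model kernel, and he gives an example of growth $k/\log k$. Theorem \ref{t:full} removes both the splitting and the ample locus hypothesis from his on-diagonal expansion. His results also hold off the diagonal, which we do not consider.

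For pseudoconvex domains, logarithms in the growth of the Bergman kernel were discovered by Herbort \cite{Her}. Kamimoto \cite{Kam} described them by Newton polyhedra in the torus invariant case. Chen and Lee \cite{CL} proved two-sided bounds in terms of the log canonical threshold for sums of squares of holomorphic functions, and found the exponent for weights whose logarithm is plurisubharmonic. The leading term at quasi-homogeneous boundary points is in \cite{BSY}. A general plurisubharmonic weight has none of these structures, and it may change sign in every frame. The resulting difficulties are discussed in \cite{BS}.

Our proof has three parts. We first make the weight monomial on a resolution, using ideals related to those of D'Angelo \cite{DA}. We next construct bounded plurisubharmonic functions with large Hessian, as in Catlin's property (P) \cite{Cat84}. This step borrows from Diederich and Forn\ae ss \cite{DF} the passage from analytic discs to algebraic varieties and the use of a stratification. Our Hessians are large only outside an exceptional set, and the third part shows that holomorphic functions cannot concentrate there.

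\subsection{Organization of the article}

Section \ref{s:res} constructs the resolution and studies the model weights along its strata. Section \ref{s:wt} constructs the bounded plurisubharmonic functions. Section \ref{s:berg} localizes the Bergman kernel and proves the three theorems. Resolution, flattening, Kodaira's lemma and basic semialgebraic geometry are used freely. The other results we quote are stated in the appendix as (A1)--(A7).

\section{Resolution of the weight}\label{s:res}

We write $\Le u$ for the Levi form of $u$, and $|\partial u|^2$ for the form $\xi\mapsto|\xi u|^2$. Inequalities between such forms are meant in the sense of currents. We abbreviate plurisubharmonic to psh. A holomorphic disc or curve is \emph{null} for $u$ if $u$ is harmonic along it. We often use that a bounded psh function on an irreducible quasi-projective variety is constant.

\subsection{Polynomial weights}

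Choose coordinates centered at $y$ in which the volume form at $y$ is Lebesgue measure, and a holomorphic frame of $F$ that is orthonormal at $y$. Given $N$, choose the frame of $L$ so that the Taylor polynomial of degree $2N$ of $\varphi$ has no pluriharmonic terms. Let $\phi_N$ be this polynomial plus $|z|^{2N}$. Near $0$ we have $\Le\phi_N\asymp\Le\varphi+\Le|z|^{2N}$. Hence $\phi_N$ is psh there, and
\begin{equation}\label{e:trunc}
|\varphi-\phi_N|\lesssim|z|^{2N},\qquad \nu_N(\gamma)=\min\{\nu(\gamma),N\ord\gamma\},
\end{equation}
where $\nu_N$ is the function $\nu$ of $\phi_N$.

In the rest of this section and the next, $\phi$ is a real polynomial without pluriharmonic terms, psh near $0$ and of finite type at $0$. We denote its invariants by $\nu,c,m$. For an arc $\gamma$ at $0$, the lowest order part of $\phi\circ\gamma$ is subharmonic and has no harmonic terms. So its mean on circles is positive, and
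\begin{equation}\label{e:arc}
\ord(\phi\circ\gamma)=2\nu(\gamma),\qquad\text{the coefficient of }|t|^{2\nu(\gamma)}\text{ in }\phi\circ\gamma\text{ is positive}.
\end{equation}

\subsection{Monomial form}

\begin{lem}\label{l:loc}
Let $\pi:(\C^n_x,0)\to(\C^n,0)$ be holomorphic and send the divisor $\{x^\alpha=0\}$ to $0$. Write $\alpha=\mu\alpha'$ with $\alpha'$ primitive. Suppose that $\nu(\pi\circ\gamma)\ge\ord(x^\alpha\circ\gamma)$ for all arcs centered on the divisor, and that equality holds, with finite value, for one arc centered at $0$. Then every Taylor monomial $x^\beta\bar x^{\beta'}$ of $\phi\circ\pi$ has $\beta+\beta'\ge2\alpha$, and
\begin{equation}\label{e:loc}
\phi\circ\pi=P(x^{\alpha'})+O(|x|\,|x^\alpha|^2),
\end{equation}
where $P(\tau)$ is a homogeneous polynomial of degree $2\mu$ in $\tau,\bar\tau$ with positive mean on circles. Moreover, equality holds for all arcs centered on the divisor near $0$.
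\end{lem}

\begin{proof}
Arcs parallel to the $i$th axis show that $\phi\circ\pi$ vanishes to order $2\alpha_i$ along $x_i=0$. This is the first claim. The sum of the monomials with $\beta+\beta'=2\alpha$ is the limit of $\epsilon^{-2|\alpha|}\phi\circ\pi(\epsilon x)$, so it is psh on $\C^n$. It is bounded, hence constant, on each orbit of the connected torus $\{t:t^{\alpha'}=1\}$. It therefore has the form $P(x^{\alpha'})$.

Let $P_0$ be the mean of $P$ on the unit circle. If $\gamma$ is centered at a point $p$ of the divisor and $x^\alpha\circ\gamma=bt^j+\cdots$, then the mean of $\phi\circ\pi\circ\gamma$ over $|t|=\epsilon$ is $|b|^2\epsilon^{2j}(P_0+O(|p|)+o(1))$. By \eqref{e:arc}, equality holds for $\gamma$ exactly when this mean is $\asymp\epsilon^{2j}$. Thus $P_0>0$, and the last claim follows.
\end{proof}

\begin{prop}\label{p:res}
There are finitely many ideals $\fa_i$, primary for the maximal ideal $\fm$ of $0$, such that $\nu(\gamma)=\max_i\ord_\gamma\fa_i$ for all arcs at $0$. There is a sequence of blow-ups $\pi:X\to\C^n$ over $0$, with $E=\pi^{-1}(0)=\bigcup E_i$ a simple normal crossing divisor, and a divisor $D=\sum\alpha_iE_i$ with $\alpha_i\ge1$, such that $\nu(\gamma)=\ord_\gamma D$. In particular
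\[
c=\min_iA(E_i)/\alpha_i=\min_i\operatorname{lct}_0(\fa_i).
\]
\end{prop}

\begin{proof}
Let $W$ be the space of holomorphic polynomials of degree at most $\deg\phi$ vanishing at $0$. In any basis $f_1,\dots,f_d$ of $W$ we can write $\phi=\sum c_{il}f_i\bar f_l$. Let $j$ be the least index for which the block $(c_{il})_{i,l\le j}$ is nonzero, and put $\fa=(f_j,\dots,f_d)$. If $b<\ord_\gamma\fa$, only indices $i,l<j$ could contribute to the coefficient of $|t|^{2b}$ in $\phi\circ\gamma$, so this coefficient vanishes. By \eqref{e:arc},
\begin{equation}\label{e:ineq}
\nu(\gamma)\ge\ord_\gamma\fa\quad\text{for every arc at }0.
\end{equation}
Finite type implies that $0$ is an isolated zero of $\fa$. We add a high power of $\fm$ to remove the other zeros.

Consider the inverse limit of the fibers over $0$ of all smooth projective modifications $X'\to\C^n$. It is compact in the classical topology. A point $(p_{X'})$ of it assigns to each rational function a value in $\mathbb P^1$, since the function becomes a morphism on some $X'$. This is a place with residue field $\C$. Hence $W$ has a basis for which every $f_{i+1}/f_i$ has value $0$. Form $\fa$ with this basis. Choose a log resolution $X'$ of $\fa$ on which these quotients are regular at $p_{X'}$, and an arc $\gamma$ through $p_{X'}$ along which no $f_i$ vanishes identically.

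The orders $o_i$ of the $f_i$ along $\gamma$ increase strictly. Among the pairs with $c_{il}\neq0$, take one minimizing $o_i+o_l$. The term $t^{o_i}\bar t^{o_l}$ of $\phi\circ\gamma$ cannot cancel, and $o_i+o_l\le2o_j$. So equality holds in \eqref{e:ineq} for $\gamma$. By Lemma \ref{l:loc} it holds for all arcs centered near $p_{X'}$.

Finitely many such neighborhoods cover the inverse limit. This gives the $\fa_i$, and the formula for all arcs that lift to a common modification. It extends to the remaining arcs by a perturbation of high order, which changes neither side. Finally, let $X$ be a log resolution of $\fm$, the $\fa_i$ and the $\fa_i+\fa_j$. The divisors of the $\fa_i$ are then locally totally ordered, and $D$ is their maximum.
\end{proof}

Lemma \ref{l:loc} now applies at every point of $E$. We write $|E_i|$ for the norm of the canonical section of $\cO(E_i)$ in a smooth metric, and put
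\[
T_i=-\log|E_i|^2,\qquad |D|=\prod|E_i|^{\alpha_i}.
\]
Fix a continuous semialgebraic function $\rho\asymp|D|^2$ near $0$, for instance $\min_i|\fa_i|^2$. Then $|\phi|\lesssim\rho$ and $|z|^{2\mathfrak t}\lesssim\rho\lesssim|z|^2$.

Locally on $X$ the Jacobian is a unit times $\prod x_i^{A(E_i)-1}$. Integration in polar coordinates gives the first of the estimates
\begin{equation}\label{e:vol}
\vol\{\rho<r\}\asymp r^c|\log r|^m,\qquad |f(0)|^2\,r^c|\log r|^m\lesssim\int_{\rho<r}|f|^2
\end{equation}
for holomorphic $f$. The second is obtained as in \cite{CL}: apply the mean value inequality to $f\circ\pi$ on the Reinhardt domain $\{|x^\alpha|^2<r/C\}$ in a polydisc centered on $m+1$ minimizing components. The first estimate also shows that $m$ does not depend on the resolution.

\subsection{Models along the strata}

We begin with notation for any simple normal crossing divisor $E$ in a smooth variety $V$. A \emph{chart} is a polydisc in algebraic local coordinates in which $E=\{x_1\cdots x_e=0\}$. Polar coordinates in $x_1,\dots,x_e$ define the real blow-up $\tilde V$, a manifold with corners. The logarithmic vector fields $x_i\partial_i$ ($i\le e$) and $\partial_i$ ($i>e$) lift to $\tilde V$. Fix Hermitian metrics $\omega$ on the tangent bundle and $g$ on the logarithmic tangent bundle. If $u$ is smooth on $\tilde V$, then $\partial u$ and $\Le u$ are smooth on the logarithmic tangent bundle over $\tilde V$.

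A \emph{stratum} $Z$ is a connected component of some $\bigcap_{j\in J}E_j$. Let $Z^\circ$ be its part outside the other components, and $\cN$ the product over $Z^\circ$ of the punctured normal bundles of the $E_j$, $j\in J$. A chart, written $x=(x_J,x')$, identifies the complement of $E$ with an open subset of $\cN$. The part of $\tilde V$ over $Z^\circ$ is $\cN/\R_+^J$, and logarithmic vectors there correspond to $(1,0)$-vectors on $\cN$.

Suppose that a $\mathbb Q$-divisor $H$ is $\mathbb Q$-linearly equivalent to an ample divisor plus an effective divisor supported in $E$. This persists when a small multiple of any $E_i$ is added to the effective part. The resulting singular metrics on $\cO(H)$ have weights $\psi_0,\psi_1,\dots$ off the support of $H$. Each is a smooth function minus a nonnegative combination of the $T_j$. On compact sets they satisfy $\Le\psi_i\gtrsim\omega$ and $\sum(\Le\psi_i+|\partial\psi_i|^2)\gtrsim g$. We normalize them to be negative on the compact set in use, and put $\Psi=\sum\psi_i$. Then
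\begin{equation}\label{e:free}
\Le\sum_ie^{\psi_i/\ell}\gtrsim e^{\Psi/\ell}\Big(\frac\omega\ell+\frac g{\ell^2}\Big),\qquad\ell\ge1.
\end{equation}
On $X$ this applies with $H=0$, and $\psi_i\asymp\log\rho$ near $E$.

We return to $X$. By Lemma \ref{l:loc}, $\phi/|D|^2$ is smooth on $\tilde X$. For a stratum $Z$ with $J\ne\emptyset$, define the \emph{model} on $\cN$ by
\[
\phi_Z(x)=\lim_{\epsilon\to0}\epsilon^{-2\sum_{j\in J}\alpha_j}\,\phi(\epsilon x_J,x').
\]
It is psh. It is of \emph{finite rank}: locally in the Zariski topology it is a finite sum of products $q\bar q'$ of regular functions. Since $|\phi_Z|\lesssim|x^\alpha|^2$, it is invariant under the identity component $G\subset(\C^*)^J$ of the stabilizer of $x^\alpha$.

Let $M_Z$ be the average of $\phi_Z$ over $(S^1)^J$. By \eqref{e:loc}, $M_Z\asymp|x^\alpha|^2$. The function $M_Z$ is psh and is multiplied by $|t|^{2\alpha_j}$ when $x_j$ is multiplied by $t\in\C^*$. So $\log M_Z$ is psh too.

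The quotients $M_{E_i}/|D|^2$ are smooth on the boundary faces of $\tilde X$, and by \eqref{e:loc} they agree where the faces meet. Extending them, we get a function $M$ with $M/|D|^2$ smooth and positive on $\tilde X$ near the boundary. In a chart,
\begin{equation}\label{e:model}
\phi-\phi_Z=O(|x_J|\,|x^\alpha|^2),\qquad M-M_Z=O(|x_J|\,|x^\alpha|^2),
\end{equation}
together with all logarithmic derivatives.

The distance to $\partial\tilde X$ is $O(\rho^\delta)$ for some $\delta>0$. Hence $\Le\log M\ge-C\rho^\delta g$. By \eqref{e:free}, for a fixed large $\ell_0$ the function
\[
\psi=\log M+\sum_ie^{\psi_i/\ell_0}
\]
is psh near $0$. It is smooth off $0$, and $e^\psi\asymp\rho$. After decreasing $\delta$, we also have
\begin{equation}\label{e:psi}
|\partial\psi-\partial\log M|_g\lesssim\rho^\delta,\qquad|\partial\psi|^2\lesssim|D|^{-2}\Le M+C\rho^\delta g.
\end{equation}

\subsection{Null curves}

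Fix a stratum $Z$ of $X$. Let $\sigma$ be the natural map from $\cN$ to the total space of $\cO(D)|_Z$; in a chart, $\sigma(x)=(x^\alpha,x')$. Let $\bar\cN$ be any normal projective variety birational to $\cN$ on which $\sigma$ is a morphism to the projective completion of this line bundle. Let $D_\infty$ be the pullback of the section at infinity.

\begin{lem}\label{l:null}
\begin{enumerate}
\item If a psh function of finite rank has a null disc, then all algebraic curves in the Zariski closure of the disc are null.
\item The function $\phi_Z$ is continuous on $\bar\cN\setminus D_\infty$, and the closure of a null algebraic curve of this set does not meet $D_\infty$.
\item The function $M_Z$ is constant on every null disc of $\phi_Z$ in $\cN$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write the function as $U(z,z)$ with $U(z,w)=\sum q_i(z)\overline{q_i'(w)}$, and fix $z_0$ on the disc. Polarization gives $U(z,w)=U(z,z_0)+U(z_0,w)-U(z_0,z_0)$ for $z,w$ on the disc. This identity extends to the Zariski closure, one variable at a time.

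(2) Take a point of $\bar\cN$ over $p\in Z$, and a chart centered at $p$. By \eqref{e:loc},
\[
\phi_Z=P(\tau)+O(|x'|\,|\tau|^{2\mu}),\qquad\tau^\mu=x^\alpha.
\]
By normality, $\tau$ is holomorphic off $D_\infty$, and $1/\tau$ is holomorphic near $D_\infty$. Continuity follows. Suppose a branch of a null curve meets $D_\infty$ over $p$. Along it $x'\to0$ and $\tau\sim bt^{-l}$ with $l\geq1$. Then $\epsilon^{2\mu l}\phi_Z(\epsilon t)$ converges locally uniformly to $P(bt^{-l})$, so $P$ is harmonic. But $P(0)=0$ and $P$ has positive mean on circles.

(3) By (1) and (2), $M_Z$ is bounded, hence constant, on each irreducible curve in the Zariski closure of the disc.
\end{proof}

The models may have null curves through every point. The next result divides them out.

\begin{prop}\label{p:red}
There are a smooth projective variety $V$ with a simple normal crossing divisor $E_V$, a nef and big effective $\mathbb Q$-divisor $D_V$ supported in $E_V$, a dominant $G$-invariant rational map $q:\cN\dashrightarrow V$, and continuous psh functions $\phi_V,M_V$ on $V\setminus D_V$, with the following properties.
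\begin{enumerate}
\item We have $\phi_Z=\phi_V\circ q$, $M_Z=M_V\circ q$ and $1+M_V\asymp|D_V|^{-2}$.
\item In the polar coordinates of a chart, $\phi_V$ and $M_V$ are real analytic and semialgebraic.
\item On $V\setminus E_V$, and on each open stratum outside $D_V$, the function $M_V$ is constant on the null discs of $\phi_V$.
\item The weights $\psi_i$ of \eqref{e:free} exist for $H=D_V$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\phi_Z=\sum c_{il}q_i\bar q_l$ with the $q_i$ linearly independent and $(c_{il})$ invertible. The span of the $q_i$ is determined by $\phi_Z$. For a local holomorphic vector field $\xi$, polarization shows that
\begin{equation}\label{e:ess}
\xi\phi_Z\equiv0\quad\Longrightarrow\quad\xi q_i\equiv0\ \text{ for all }i.
\end{equation}
In particular $q=(q_i)$ is $G$-invariant. By homogeneity the span is stable under $\R_+^J$, hence under $(\C^*)^J$. So $\phi_Z$ and its average $M_Z$ are both polynomials in $q,\bar q$. They descend to psh functions $\phi_V,M_V$ on a Zariski open part of any smooth projective model $V$ of the image of $q$.

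By flattening, we can choose $V$ and $\bar\cN$ so that $q:\bar\cN\to V$ is an equidimensional morphism. On $\bar\cN$ we have $1+M_Z\asymp|D_\infty|^{-2}$. No component of $D_\infty$ dominates $V$, so each maps onto a prime divisor of $V$. For any prime divisor of $\bar\cN$ mapping onto a prime divisor of $V$, its coefficient in $D_\infty$ divided by its ramification index is the generic pole order of $(1+M_V)^{1/2}$ along the image. Hence $D_\infty=q^*D_V$ for an effective $\mathbb Q$-divisor $D_V$. This gives (1), which persists under further blow-ups of $V$. We take $E_V$ to contain $D_V$ and the poles of the $q_i$.

In a chart disjoint from $D_V$, the bounded function $\phi_V$ is a power series in monomials $x^\beta\bar x^{\beta'}$ with exponents bounded below. Boundedness forces $\beta+\beta'\ge0$, which gives (2). The limit of $\phi_V(\epsilon x_J,x')$ is bounded and psh in $x_J\in(\C^*)^J$, so it does not depend on $x_J$. Thus $\phi_V$ is continuous, and its restrictions to the open strata are psh of finite rank. The same holds for $M_V$.

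A null algebraic curve of $\phi_V$ is the image of a null curve in $\bar\cN$, so its closure misses $D_V$. As in Lemma \ref{l:null}(3), $M_V$ is therefore constant on the Zariski closure of a null disc. This proves (3).

The function $\log(1+M_V)$ defines a bounded semipositive metric on $\cO(D_V)$, so $D_V$ is nef. Consider its nef reduction (A4). A general fiber is compact and disjoint from $D_V$, so $\phi_V$ is constant on it. By \eqref{e:ess} the fiber is a point. Hence every curve through a very general point of $V$ meets $D_V$.

If $\Le\phi_V$ were everywhere degenerate, its kernel would foliate an open set by null leaves. A very general point would then lie on a curve missing $D_V$, which is impossible. So $\Le\phi_V>0$ somewhere. The same is then true of $\Le M_V$, which is an average of rotations of $\Le\phi_V$. Thus $D_V^{\dim V}>0$ and $D_V$ is big. Kodaira's lemma gives (4), after we blow up and enlarge $E_V$.
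\end{proof}

\section{Bounded plurisubharmonic weights}\label{s:wt}

\subsection{An inequality between Levi forms}

We treat two cases together.
\begin{itemize}
\item[(I)] $V=X$, $Q=\partial\tilde X$, $\Lambda=|D|^{-2}\Le\phi$ and $\Lambda'=|D|^{-2}\Le M$.
\item[(II)] $V$ is as in Proposition \ref{p:red}, $Q=\{M_V\le C\}\subset\tilde V$ for a given $C$, $\Lambda=\Le\phi_V$ and $\Lambda'=\Le M_V$.
\end{itemize}
In both cases $Q$ is compact. Over each open stratum in $Q$, the forms $\Lambda$ and $\Lambda'$ are positive multiples of the Levi forms of two psh functions $\phi_*$ and $M_*$ on the corresponding $\cN$, and $M_*$ is constant on the null discs of $\phi_*$. For the open stratum of $V$ itself we read $\cN=V\setminus E_V$.

\begin{prop}\label{p:levi}
There is $a>0$ with the following property. For every $\ell\ge1$ there is a psh function $\lambda_\ell\geq0$, defined off the divisor in a fixed neighborhood of $Q$ and bounded independently of $\ell$, such that
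\begin{equation}\label{e:levi}
\ell\Lambda'\lesssim\Le\lambda_\ell+\ell^a\big(\Lambda+\dist(\cdot,Q)\,g\big)\qquad\text{on }\{\Psi>-\ell\}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1.} Work in a chart, where we may take $\Lambda$ to be real analytic and semialgebraic. We claim that there are finitely many real polynomials $u_l$ in the polar coordinates such that, for $p\in Q$ and a logarithmic vector $\xi$ at $p$,
\begin{equation}\label{e:imp}
\Lambda(\xi)=0\ \text{ and }\ \xi u_l=0\text{ whenever }u_l(p)=0\quad\Longrightarrow\quad\Lambda'(\xi)=0.
\end{equation}
By induction on dimension, partition $Q$ into finitely many semialgebraic real analytic submanifolds $\Sigma$ with three properties. First, $\Sigma$ lies over one open stratum. Second, it is open in the regular locus of its Zariski closure. Third, if $\hat\Sigma\subset\cN$ is its preimage and $K$ is the kernel of the two-form $dd^c\phi_*|_{\hat\Sigma}$, then $K$ and $K\cap iK$ have constant rank. The induction works because each condition can be arranged off a semialgebraic subset of smaller dimension. Let the $u_l$ be generators of the ideals of all the $\Sigma$.

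Suppose that $p\in\Sigma$ and $\xi\ne0$ satisfy the hypothesis of \eqref{e:imp}. Then the real and imaginary parts of $\xi$ are tangent to $\hat\Sigma$. Since $\Le\phi_*\ge0$, they lie in $K$. As the two-form is closed, $K$ is integrable. Its leaf $O$ through a lift of $p$ is a CR submanifold with $\xi\in T^{1,0}O$, and $d^c\phi_*|_O$ is closed. By Stokes' theorem, every small holomorphic disc with boundary in $O$ has zero $dd^c\phi_*$-area. Such a disc is null, so $M_*$ is constant on it. By (A5), $\xi$ is a limit of tangent vectors to such discs. Thus $\Lambda'(\xi)=0$.

\emph{Step 2.} Let $\theta(\xi)$ be the distance, truncated at $1$, from a unit vector $\xi$ to the semialgebraic set of unit vectors over $Q$ on which $\Lambda'$ vanishes. Then $\Lambda'(\xi)\lesssim\theta(\xi)$. For $0<s\le1$, consider the compact set of unit vectors over a closed subchart that satisfy
\[
\theta(\xi)\ge s,\qquad s^2|\xi u_l|^4\le|u_l|\quad\text{for all }l.
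\]
By \eqref{e:imp}, $\Lambda(\xi)+\dist(\cdot,Q)$ has no zero on this set. Its minimum is a positive semialgebraic function of $s$, so it is $\gtrsim s^{N}$ for some $N$. Outside this set, either $\theta<s$ or $|u_l|^{-1/2}|\xi u_l|^2>1/s$ for some $l$.

Cover $Q$ by finitely many subcharts, and take smooth cutoffs $\zeta\ge0$ in the charts that equal one on the subcharts. Summing over the charts, put
\[
b=\sum\zeta\sum_l|u_l|^{3/2},\qquad h=\sum\zeta\sum_l|u_l|^{-1/2}|\partial u_l|^2.
\]
We have shown that, almost everywhere near $Q$,
\begin{equation}\label{e:loj}
\Lambda'\lesssim s(g+h)+s^{-N}\big(\Lambda+\dist(\cdot,Q)\,g\big).
\end{equation}

\emph{Step 3.} Both $b$ and $|\partial b|_g$ are bounded. Approximating $|u|^{3/2}$ by $(u^2+\epsilon^2)^{3/4}$ gives $\Le b\ge\frac34h-Cg$. Hence $\Le(e^{\Psi/\ell}b)\ge e^{\Psi/\ell}(\frac34h-Cg)$. By \eqref{e:free}, for $C'$ large the function
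\[
\lambda_\ell=\ell^{-2}e^{\Psi/\ell}b+C'\sum_ie^{\psi_i/\ell}
\]
satisfies $\Le\lambda_\ell\gtrsim\ell^{-2}e^{\Psi/\ell}(g+h)$. Now take $s=\ell^{-3}$ in \eqref{e:loj}, and $a=3N+1$.
\end{proof}

\subsection{Weights on a shell}

Fix finitely many charts of $X$ whose halves cover $E$. For $1\le R\le\sqrt k$ put $r=R/k$ and
\[
S=\{r<e^\psi<2r\},\qquad S'=\{r/C_0<\rho<C_0r\},\qquad\Omega=\{e^\psi<C_1r\}.
\]
Here $C_0\ge2$ is so large that $S'$ contains every point of a chart at which $|x^\alpha|$ is within a factor $2$ of its value at a point of $S$. The constant $C_1$ is so large that $\Omega\supset\{\rho<C_0^4r\}$. For large $k$ the domain $\Omega$ is pseudoconvex.

\begin{prop}\label{p:gain}
Given $\eta>0$, there is $R_0$ with the following property. For $R_0\le R\le\sqrt k$ there are a psh function $\lambda$ on $\Omega$, bounded independently of $\eta,k,R$, and an open set $S_0\subset S$, such that
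\begin{gather}
\Le(k\phi+\lambda)\ge\eta^{-1}|\partial\psi|^2\quad\text{on }S_0,\label{e:gain}\\
\int_{S\setminus S_0}|f|^2e^{-k\phi}\le\eta\int_{S'}|f|^2e^{-k\phi}\quad\text{for all }f\in\cO(S').\label{e:thin}
\end{gather}
\end{prop}

\begin{proof}
Let $\Lambda=|D|^{-2}\Le\phi$, so that $k\Le\phi\asymp R\Lambda$ on $S$. Put
\[
\Gamma=\frac\omega{\log k}+\frac g{\log^2k},\qquad\lambda_*=\sum_ie^{\psi_i/\log k}.
\]
On $\Omega\cap\{e^\psi\ge r/2\}$ we have $\Psi\gtrsim-\log k$, and so $\Le\lambda_*\gtrsim\Gamma$ by \eqref{e:free}. An error $k^{-\delta}g$ is at most $\Gamma$ for large $k$, even after multiplication by a power of $\log k$. Let $a$ be an exponent valid in Proposition \ref{p:levi} for $X$ and for the reductions of all its strata.

\emph{Step 1: the case $R\ge(\log k)^{a+1}$.} Take $\lambda=\lambda_\ell+\lambda_*$, with $\lambda_\ell$ from case (I) and $\ell=C\log k$. By \eqref{e:levi} and \eqref{e:psi}, $\Le(k\phi+\lambda)\gtrsim\log k\,|\partial\psi|^2$ on all of $S$. So we may take $S_0=S$.

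\emph{Step 2: the weight for $R<(\log k)^{a+1}$.} Fix a small $\varepsilon>0$. Let $Z$ be a stratum with index set $J$, and $q:\cN\dashrightarrow V$ its reduction. The fibers of $\sigma$ are finite unions of $G$-orbits. Hence there is a proper algebraic subset $\Xi$ of the total space of $\cO(D)|_Z$, containing the fibers over $Z\setminus Z^\circ$, off whose preimage $q$ is regular and avoids $E_V$. By \L ojasiewicz's inequality, we can choose $\ell=C\log R$ so that, with the function $\Psi$ of $V$,
\[
\Psi\circ q>-\ell\quad\text{wherever }M_Z\asymp1\text{ and }\dist(\sigma,\Xi)>\tfrac12R^{-3n-1}.
\]
Let $\delta_r\in\R_+^J$ multiply $x^\alpha$ by $r^{-1/2}$. Take $\lambda_\ell$ from case (II), with a constant $C$ much larger than $C_1$. Then $u=\lambda_\ell\circ q\circ\delta_r$ extends to a bounded psh function on $\{M_Z<Cr\}\subset\cN$. Let $S_Z$ be the set of points $x\in S$ near $Z$ for which, in one of the half charts,
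\[
T_j>\varepsilon\log k\quad(j\in J),\qquad\dist(\sigma(\delta_rx),\Xi)>R^{-3n-1}.
\]

We transfer $u$ to the part of $\Omega$ near $Z$ where $T_j>\frac\varepsilon2\log k$ for all $j\in J$, by the patching method of \cite{BK}. There $|x_J|\lesssim k^{-\varepsilon/4}$. In each chart meeting $Z$ put
\[
u^{\rm ch}(x)=\sup_{|t|\le k^{-\varepsilon/8}}u(t\cdot x),\qquad t\cdot x=(e^{t_1}x_1,\dots,e^{t_e}x_e,x_{e+1}+t_{e+1},\dots,x_n+t_n).
\]
This function is psh. The supremum over $|t|\le\delta$ is a bounded convex increasing function of $\log\delta$, for $\delta$ up to a fixed size. So multiplying the radius $k^{-\varepsilon/8}$ by a constant changes it by $O(1/\varepsilon\log k)$. The identifications with $\cN$ given by two charts differ by $O(|x_J|)$ in the logarithmic metric. Therefore the functions $u^{\rm ch}$ of two charts differ by $O(1/\varepsilon\log k)$ on the overlap.

Choose smooth functions $\zeta^{\rm ch}\in[-1,0]$ on $X$, equal to $0$ on the half chart and to $-1$ near the boundary of the chart. For $C$ large put
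\[
u^\sharp=\max_{\rm charts}\Big(u^{\rm ch}+\frac C{\varepsilon\log k}\,\zeta^{\rm ch}\Big).
\]
Then $-1\le u^\sharp\le C$ for large $k$, and $\Le u^\sharp\ge-C_\varepsilon\Gamma$.

On $S_Z$, inequality \eqref{e:levi} applies to each translate $u(t\cdot x)$, because $k^{-\varepsilon/8}$ is much smaller than $R^{-3n-1}$. We have $\Le M_Z\ge M_Z|\partial\log M_Z|^2$. By \eqref{e:model} and \eqref{e:psi}, translating, and replacing $\phi_Z$ and $\log M_Z$ by $\phi$ and $\psi$, costs only a multiple of $k^{-\delta}\ell^ag$ for some $\delta=\delta(\varepsilon)>0$. A lower bound for the Levi form by a continuous form passes to suprema. Thus
\begin{equation}\label{e:sharp}
\ell\,|\partial\psi|^2\le C(\Le u^\sharp+\ell^a\Lambda)+C_\varepsilon\Gamma\qquad\text{on }S_Z.
\end{equation}

Next we cut off $u^\sharp$. Let $\beta$ be smooth, with $-1\le\beta\le0$, $\beta=-1$ on $(-\infty,\frac23]$ and $\beta=0$ on $[\frac34,\infty)$. Put
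\[
\lambda_Z=\max\Big\{0,\ u^\sharp+2+C_2(\psi-\log r)+C_3\sum_{j\in J}\beta\Big(\frac{T_j}{\varepsilon\log k}\Big)\Big\}.
\]
Choose $C_2$ and then $C_3$, independent of $\varepsilon$, so that the second entry is below $-1$ if $e^\psi\le r/2$ or if some $T_j\le\frac23\varepsilon\log k$. Then $\lambda_Z$ extends by zero to $\Omega$. It is bounded, satisfies $\Le\lambda_Z\ge-C_\varepsilon\Gamma$, and satisfies \eqref{e:sharp} in place of $u^\sharp$.

For $\vartheta=\vartheta(\varepsilon)\in(0,1]$ small enough, the function $\lambda=\lambda_*+\vartheta\sum_Z\lambda_Z$ is psh. Since $\ell^a\le R$ for large $R$, we get
\[
\Le(k\phi+\lambda)\gtrsim\vartheta\log R\,|\partial\psi|^2\qquad\text{on }S_0\coloneqq\bigcup_ZS_Z.
\]
This is \eqref{e:gain} once $R_0$ is large in terms of $\varepsilon$ and $\eta$.

\emph{Step 3: proof of \eqref{e:thin}.} Every point of $S$ has some $T_i\ge\varepsilon_0\log k$, with $\varepsilon_0>0$ fixed. Take $\varepsilon$ much smaller than $\varepsilon_0$. For $x\in S\setminus S_0$ let $J=\{j:T_j>\varepsilon\log k\}$, and let $Z$ be the nearby stratum. One of the following holds:
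\begin{itemize}
\item[(a)] $4\log R\le T_j\le\varepsilon\log k$ for some $j$;
\item[(b)] $T_j<4\log R$ for all $j\notin J$, and $\dist(\sigma(\delta_rx),\Xi)\le R^{-3n-1}$.
\end{itemize}
In a chart, the volume form is comparable to $|x^A|^2$ times Lebesgue measure in the logarithmic coordinates, where $A=(A(E_i))$. We therefore estimate the holomorphic function $x^Af$ with respect to the latter measure.

In case (a), take $i$ with $T_i\ge\varepsilon_0\log k$, and consider the orbits
\[
t\longmapsto(t^{-\alpha_j}x_i,\ t^{\alpha_i}x_j),
\]
with the other coordinates fixed. Restrict to the annulus $R^{-1}\ge|x_j|\ge k^{-\varepsilon_1}$ in an orbit, where $\varepsilon_1>0$ is fixed and so small that $T_i\ge\frac12\varepsilon_0\log k$ throughout. Since $x^\alpha$ is constant on it, the annulus lies in $S'$. The model for $\{i,j\}$ is constant on it too. By \eqref{e:model}, $k\phi$ therefore varies by $O(R(|x_i|+|x_j|))=O(1)$.

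Expand $x^Af$ in a Laurent series in $t$. The terms are orthogonal on circles. The subannulus described by (a) carries a fraction $O(\varepsilon)$ of the mass of the constant term. Its logarithmic distance from both ends is $\gtrsim\log R$, so it carries a fraction $O(R^{-\delta})$ of the mass of every other term, for a fixed $\delta>0$. By Fubini's theorem, the set (a) contributes $O(\varepsilon+R^{-\delta})\int_{S'}|f|^2e^{-k\phi}$.

In case (b), cover the set by polydiscs $B$ of radius $1/R$ in the logarithmic coordinates, whose doubles have bounded overlap. As $|\partial(k\phi)|_g\lesssim R$, the weight is constant up to a bounded factor on $2B$. On $B$ we have $|x_j|\gtrsim R^{-2}$ for the components $E_j$ with $j\notin J$. Hence $\sigma\circ\delta_r$ pushes the normalized measure of $B$ to a measure of density $O(R^{6n})$. The tube of radius $R^{-3n-1}$ about $\Xi$ has volume $O(R^{-6n-2})$ on compact sets. So the set (b) occupies a fraction $O(R^{-2})$ of $B$. By the mean value inequality on $2B$, it contributes $O(R^{-2})\int_{S'}|f|^2e^{-k\phi}$.

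Choosing first $\varepsilon$ and then $R_0$ completes the proof.
\end{proof}

\section{Bergman kernel asymptotics}\label{s:berg}

For $e\in F_y$, and with the frame of $L$ understood, we use the extremal characterization
\begin{equation}\label{e:ext}
I_k(e)\coloneqq\min\{\|s\|^2:s\in H^0(Y;F\otimes L^k),\ s(y)=e\}=\langle\Pi_k(y,y)^{-1}e,e\rangle.
\end{equation}
Fix a smooth function $\chi_*$ with values in $[0,1]$, equal to $1$ near $(-\infty,1]$ and to $0$ near $[2,\infty)$.

\subsection{Localization}

\begin{lem}\label{l:amp}
A point of finite type lies in the ample locus.
\end{lem}

\begin{proof}
Suppose that $\int_W(iR^L)^{\dim W}=0$ for an irreducible analytic set $W\ni y$ of positive dimension. Then $iR^L$ is degenerate everywhere on $W$. Where it has locally constant rank, its kernel has complex leaves. These give null discs arbitrarily close to $y$, contrary to (A2). Now apply (A3).
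\end{proof}

\begin{lem}\label{l:crude}
Let $y$ lie in the ample locus, and let $N\ge n$. Let $\psi$ be psh near $y$ and smooth off $y$, with $e^\psi\lesssim|z|^2$. Suppose $k$ is large and $r$ is small, and put $\chi=\chi_*(e^\psi/r)$. For each holomorphic section $f$ on $\{e^\psi<2r\}$ there is $v$ with $\chi f-v\in H^0(Y;F\otimes L^k)$, $v(y)=0$ and
\[
\int_Y|v|^2\max(1,e^{-N\psi})\lesssim r^{-N-1}\int_{r<e^\psi<2r}|f|^2.
\]
Here the maximum is read as $1$ away from $y$.
\end{lem}

\begin{proof}
Let $\lambda=\zeta\cdot(N\psi+\log(r+e^\psi))$, where $\zeta$ is a fixed cutoff near $y$. Uniformly in $r$, its Levi form is at least $C^{-1}|\partial\chi|^2$ minus a fixed Hermitian form. Let $h_0$ be the singular metric in the definition of the ample locus. Then $h_0\gtrsim h^L$ on $Y$ and $h_0\asymp h^L$ near $y$.

Give $L^k$ the metric $(h^L)^{k-k_0}h_0^{k_0}e^{-\lambda}$. For a fixed large $k_0$, the Nakano curvature of $F\otimes K_Y^{-1}\otimes L^k$ is at least $C^{-1}|\partial\chi|^2$ plus a positive form. As $L$ is big, $Y$ has a Stein Zariski open subset on which these data are smooth. Solve $\bar\partial v=f\bar\partial\chi$ there by (A1). The section $\chi f-v$ is square integrable, so it extends to $Y$. Since $e^{-N\psi}$ is not integrable at $y$, we have $v(y)=0$.
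\end{proof}

Now let $y$ be of finite type. Take $\phi=\phi_N$ in \eqref{e:trunc} with $N\ge2\mathfrak t$. Then $\phi$ has the same function $\nu$ as $\varphi$, and
\begin{equation}\label{e:close}
|\varphi-\phi|\lesssim\r ho^2 .
\end{equation}
Put $\Omega_R=\{k\rho<R\}$ and $w_R=\max(1,R/k\rho)$, with $w_R=1$ away from $y$.

\begin{prop}\label{p:cut}
Given $N\ge n$ and $\eta>0$, there is $R_0$ such that the following holds for $R_0\le R\le k^{1/4}$. There is a function $\chi$ with values in $[0,1]$, equal to $1$ on $\Omega_{R/C_0}$ and to $0$ off $\Omega_{C_0R}$. Every holomorphic section $f$ on $\Omega_{C_0R}$ admits $s\in H^0(Y;F\otimes L^k)$ with $s(y)=f(y)$ and
\[
\|w_R^N(s-\chi f)\|\le\eta\,\|f\|_{\Omega_{C_0R}\setminus\Omega_{R/C_0}}.
\]
If $\phi$ and $\rho$ are quasi-homogeneous of the same weight, the same holds for entire functions on $\C^n$ with weight $e^{-\phi}$, with $k=1$ and for all $R\ge R_0$.
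\end{prop}

\begin{proof}
We first solve locally, for $R_0\le R\le\sqrt k$. Let $r=R/k$ and $\chi=\chi_*(e^\psi/r)$. Apply (A1) on the domain $\Omega$ of Proposition \ref{p:gain}, with the weight
\[
k\phi+\lambda+e^\psi/r+2N(\psi-\log r).
\]
Its Levi form dominates $|\partial\psi|^2$ on $S$, and an arbitrarily large multiple of it on $S_0$. By \eqref{e:gain} and \eqref{e:thin}, for any $\eta'>0$ and $R_0$ large we obtain $v$ with
\begin{equation}\label{e:step}
\chi f-v\in\cO(\Omega_{C_0^4R}),\qquad\|w_R^Nv\|_{\Omega_{C_0^4R}}\le\eta'\|f\|_{\Omega_{C_0R}\setminus\Omega_{R/C_0}}.
\end{equation}
In particular $v(y)=0$. By \eqref{e:close}, $k(\varphi-\phi)$ is bounded on $\Omega_{C_0^4\sqrt k}$. So \eqref{e:step} also holds for sections of $F\otimes L^k$ with their given norms.

We iterate at the levels $R_j=C_0^{3j}R$, with $f_0=f$ and $f_{j+1}=\chi_jf_j-v_j$. On the shell of level $R_{j+1}$ we have $f_{j+1}=-v_j$. Hence $\|w_R^Nv_j\|$ is at most $\eta'^{\,j+1}$ times the norm of $f$ on the first shell. Also
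\[
\chi_jf_j=\chi_0f-\sum_{i<j}\chi_{i+1}v_i.
\]
When $R_j$ first exceeds $\sqrt k$ we have $j\gtrsim\log k$, and we apply Lemma \ref{l:crude} to $f_j$ with exponent $2N$. It loses a fixed power of $k$, which the factor $\eta'^{\,j}$ absorbs if $\eta'$ is small. This gives $s$.

In the quasi-homogeneous case, rescaling gives \eqref{e:step} with $k=1$ for every $R\ge R_0$. We continue the iteration indefinitely and let $s=\lim\chi_jf_j$.
\end{proof}

\subsection{Leading asymptotic}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $V_k=k^{-c_y}(\log k)^{m_y}$, and define the scalar quantity
\[
I(k,R)=\min\Big\{\int_{\Omega_R}|f|^2e^{-k\phi}:f\in\cO(\Omega_R),\ f(0)=1\Big\}.
\]
For fixed $R$, the function $k\phi$ is bounded on $\Omega_R$, so $I(k,R)\asymp V_k$ by \eqref{e:vol}. On $\Omega_R$ the norm of a section agrees with the flat norm with weight $e^{-k\phi}$ up to a factor $1+o(1)$. Given $\eta>0$, Proposition \ref{p:cut} therefore shows that for every sufficiently large fixed $R$,
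\begin{equation}\label{e:sand}
(1-o(1))\,I(k,R)\le I_k(e)\le(1+\eta+o(1))\,I(k,R),\qquad|e|=1.
\end{equation}
Thus $I_k(e)\asymp V_k$. It remains to show that $I_k(e)/V_k$ has a limit independent of $e$.

Fix such an $R$. Let $I_d(k,R)$ be the same minimum taken over polynomials of degree at most $d$. We claim that for some $d$ and all large $k$,
\begin{equation}\label{e:poly}
I(k,R)\le I_d(k,R)\le(1+3\eta)\,I(k,R).
\end{equation}
Choose $r=CR/k$ and a fixed $R'$ so that $\Omega_R\subset\{e^\psi<r/2\}$ and $\{e^\psi\le2r\}\subset\Omega_{R'}$. Let $f$ be the minimizer for $I(k,R')$. By \eqref{e:sand}, $I(k,R')\le(1+2\eta)I(k,R)$ for large $k$.

On a fixed small ball $U$, solve $\bar\partial v=f\bar\partial\chi_*(e^\psi/r)$ by (A1) with the weight
\[
N(\psi-\log r)+\log(1+e^\psi/r),\qquad N\ge n.
\]
Then $v(0)=0$, and $\int_{\Omega_R}|v|^2\lesssim2^{-N}V_k$ with a constant independent of $N$. The holomorphic function $\tilde f=\chi_*(e^\psi/r)f-v$ satisfies $\int_U|\tilde f|^2=O(k^{N+1})$. The set $\Omega_R$ lies in a ball of radius $O(k^{-1/2\mathfrak t})$. So on $\Omega_R$, the function $\tilde f$ differs from its Taylor polynomial of degree $d$ by $O(k^{(N+1)/2-d/2\mathfrak t})$. Choosing first $N$ and then $d$ gives \eqref{e:poly}.

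The number $I_d(k,R)$ is a quotient of two minors of the Gram matrix with entries
\[
\int_{\Omega_R}z^\beta\bar z^{\beta'}e^{-k\phi},\qquad|\beta|,|\beta'|\le d.
\]
As $k\phi$ is bounded on $\Omega_R$, these integrands are globally subanalytic in $(k,z)$ for real $k$. By (A6), the bounded function $I_d(k,R)/V_k$ has a limit as $k\to\infty$. Since $\eta$ is arbitrary, \eqref{e:sand} and \eqref{e:poly} show that $I_k(e)/V_k$ converges to a positive constant, uniformly for $|e|=1$. The theorem follows from \eqref{e:ext}.
\end{proof}

\subsection{Growth exponent}

\begin{proof}[Proof of Theorem \ref{t:exp}]
Let $c_N$ and $\rho_N$ belong to the polynomial $\phi_N$. By \eqref{e:trunc}, we have $\nu_N(E)=\min\{\nu(E),N\ord_E\fm\}$. So $c_N$ decreases to $c_y$. Each $c_N$ is the log canonical threshold of an ideal in $n$ variables, by Proposition \ref{p:res}. Hence $c_y$ is rational by (A7).

Since $|z|^{2N}\lesssim\rho_N$, the function $k\varphi$ is bounded on $\{k\rho_N<1\}$. Thus \eqref{e:vol} gives $I_k(e)\gtrsim k^{-c_N}$ for $|e|=1$.

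For the opposite bound, take a regularized maximum of $\phi_N$ and $d\log(1+|z|^2)-C$ on a small ball, with suitable $d$ and $C$. This gives a semipositive metric on $\cO_{\mathbb P^n}(d)$ whose weight near $0$ is $\phi_N$. By Theorem \ref{t:main}, there is a holomorphic function $f$ on a fixed ball with
\[
f(0)=1,\qquad\int|f|^2e^{-k\phi_N}\lesssim k^{-c_N}(\log k)^{n-1}.
\]
On $\{|z|^2<2k^{-1/N}\}$ the function $k(\varphi-\phi_N)$ is bounded. Apply Lemma \ref{l:crude} to $fe$, with $\psi=\log|z|^2$, exponent $n$ and $r=k^{-1/N}$. This yields
\[
I_k(e)\lesssim k^{-c_N+(n+1)/N}(\log k)^{n-1}.
\]
Letting $N\to\infty$ proves the theorem.
\end{proof}

\subsection{Complete expansion}

We first deduce rapid decay from Proposition \ref{p:cut}. Write $t(u,R)$ for the norm of $u$ outside $\Omega_R$.

\begin{lem}\label{l:tail}
Let $\mathcal H$ be a Hilbert space of holomorphic sections for which the conclusion of Proposition \ref{p:cut} holds. Let $f\in\mathcal H$ and $u\in L^2$, and suppose that $f-u$ is orthogonal to all elements of $\mathcal H$ vanishing at $y$. Then for every $N\geq n$,
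\[
\sup_RR^Nt(f,R)\le C_N\Big(\|f\|+\|u\|+\sup_RR^Nt(u,R)\Big),
\]
where $R\geq 1$ is subject to the upper bound, if any, in that proposition.
\end{lem}

\begin{proof}
Put $b=C_0^2$, $t_j(f)=t(f,b^j)$ for $j\ge0$, and $t_{-1}(f)=\|f\|$. Let
\[
\theta_j=\max_{i\le j}b^{Ni}t_i(f),\qquad\Theta=\sup_ib^{Ni}t_i(u).
\]
Apply Proposition \ref{p:cut} to $f$ at the level $R=C_0^{2j+1}$, with exponent $2N$ and $\eta=b^{-4N}/4$. The section $f-s=(1-\chi)f+(\chi f-s)$ is orthogonal to $f-u$. Hence
\[
t_{j+1}(f)^2\le\langle f,(1-\chi)f\rangle\le t_j(f)\big[t_j(u)+\eta\|w_R^{-2N}(u-f)\|\big].
\]
Summing over the shells gives $\|w_R^{-2N}(u-f)\|\le2b^{2N-Nj}(\theta_j+\Theta)$. It follows that $\theta_{j+1}\le\max(\theta_j,4b^{2N}\Theta)$ for all $j$ beyond a threshold depending on $N$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:full}]
The model $\phi_0$ is psh, being a limit of rescalings of $\varphi$. Given an arc $\gamma$, replace $t$ by a power so that $\beta=\min_j\ord\gamma_j/w_j$ is an integer. Then
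\[
\varphi\circ\gamma=\phi_0(a_1t^{\beta w_1},\dots,a_nt^{\beta w_n})+o(|t|^{\beta d})\quad\text{with }a\ne0.
\]
By hypothesis, $2\nu(\gamma)=\beta d$ for both $\varphi$ and $\phi_0$, and $d$ is even. So $y$ is of finite type, and we may take $\rho=\sum|z_j|^{d/w_j}$ for both weights.

Put $\epsilon=k^{-1/d}$ and replace $z_j$ by $\epsilon^{w_j}z_j$. Apart from the Jacobian factor $\epsilon^{2\sum w_j}$, the norm of sections on $\{\rho<k^\delta\}$ is given by a matrix weight $(1+T_k)e^{-\phi_0}$. Extend $T_k$ by zero to $\C^n$. For $\delta>0$ small, Taylor's formula gives $T_k=O(\epsilon^{1/2})$ and
\begin{equation}\label{e:T}
T_k=\sum_{j=1}^l\epsilon^jp_j+O\big(\epsilon^{l+1}(1+\rho)^{C_l}\big)\quad\text{on }\C^n,
\end{equation}
with matrix polynomials $p_j$. Outside $\{\rho<k^\delta\}$ this holds because any power of $1/\epsilon$ is bounded there by a power of $\rho$.

Let $\mathcal H_k$ be the space of entire functions with weight $(1+T_k)e^{-\phi_0}$. This weight is comparable to $e^{-\phi_0}$, so Proposition \ref{p:cut} holds in $\mathcal H_k$ uniformly in $k$. It also holds on $Y$. By Lemma \ref{l:tail} with $u=0$, the minimizers of \eqref{e:ext} in both spaces have relative mass $O(k^{-\infty})$ outside $\{\rho<k^\delta/C_0^2\}$. Proposition \ref{p:cut} at the level $k^\delta/C_0$ transfers each minimizer to the other space. Thus the two extremal problems agree up to a factor $1+O(k^{-\infty})$, and it suffices to expand the kernel of $\mathcal H_k$ at $0$.

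Let $\Pi^0$ be the Bergman projection for $e^{-\phi_0}$, and let $K_e$ represent $f\mapsto\langle f(0),e\rangle$. Applying Proposition \ref{p:cut} to a constant shows that $K_e\neq0$ for $e\ne0$. The kernel of $\mathcal H_k$ at $0$ has matrix coefficients
\[
\big\langle(1+\Pi^0T_k\Pi^0)^{-1}K_e,K_{e'}\big\rangle=\sum_{j\ge0}(-1)^j\big\langle(\Pi^0T_k)^jK_e,K_{e'}\big\rangle.
\]
Let $\mathcal S$ be the Fr\'echet space of those $u$ with $(1+\rho)^Nu\in L^2(e^{-\phi_0})$ for all $N$. By Lemma \ref{l:tail}, $K_e\in\mathcal S$ and $\Pi^0$ is continuous on $\mathcal S$. Truncating the series and inserting \eqref{e:T} gives a complete expansion in powers of $\epsilon$, with the stated leading term.

Finally, the involution $z_j\mapsto(-1)^{w_j}z_j$ preserves $\phi_0$, $\Pi^0$ and $K_e$, and multiplies $p_j$ by $(-1)^j$. So the odd powers of $\epsilon$ do not occur.
\end{proof}

\begin{example}[Pullbacks]\label{ex}
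Let $L$ be the pullback of a positive bundle by a holomorphic map $f$, and let $y$ be isolated in its fiber. Then $\nu(\gamma)=\ord(f\circ\gamma)$. So $y$ is of finite type, and $c_y$ is the log canonical threshold of the ideal of the fiber. For a branched covering of Riemann surfaces of local degree $r/2$ this is $2/r$, as in \cite{MS}.

The same computation applies to the local weight $|f|^2$, which can be realized on $\mathbb P^n$ as in the proof of Theorem \ref{t:exp}. For $0\le m\le n-1$ and $b>m+1$, take
\[
f=(z_1\cdots z_{m+1},\ z_1^b,\dots,z_{m+1}^b,\ z_{m+2},\dots,z_n).
\]
The volume of $\{|f|^2<r\}$ is comparable to $r^{n-m}|\log r|^m$. Theorem \ref{t:main} therefore gives growth $Ck^{n-m}(\log k)^{-m}$. The case $n=2$, $m=1$, $b=3$ is the weight of \cite{Her}, and agrees with the example in \cite{Chi}.
\end{example}

\appendix
\section{Quoted results}

\begin{enumerate}
\item[(A1)] \emph{H\"ormander's estimate} \cite{Blo,Dem}. Let $w$ be psh on a pseudoconvex domain. Let $\beta$ be a $\bar\partial$-closed $(0,1)$-form with $|\beta|^2\le H\Le w$ as Hermitian forms, where $H\ge0$ is locally bounded. Then $\bar\partial v=\beta$ has a solution with $\int|v|^2e^{-w}\le\int He^{-w}$. Likewise, on a Stein manifold, suppose that a Hermitian holomorphic bundle has Nakano curvature at least $\theta\otimes\operatorname{Id}$ for a positive $(1,1)$-form $\theta$. Then $\bar\partial v=\beta$ is solvable for closed $(n,1)$-forms with values in the bundle, and $\|v\|^2\le\int|\beta|_\theta^2$.

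\item[(A2)] \emph{Openness of finite type} \cite{DA}. The points of finite type of a smooth real hypersurface form an open set. Applied to $\{\operatorname{Re}w+\varphi(z)=0\}$, this excludes null discs near a point of finite type.

\item[(A3)] \emph{The ample locus} \cite{Siu,CT}. Let $L$ be semipositive, and suppose that $\int_W(iR^L)^{\dim W}>0$ for every irreducible analytic set $W\ni y$ of positive dimension, including $W=Y$. Then $L$ is big and $y$ lies in its ample locus.

\item[(A4)] \emph{Nef reduction} \cite{Nef}. For a nef divisor $H$ on a normal projective variety there is a dominant rational map with compact connected general fibers on which $H$ is numerically trivial. Every irreducible curve through a very general point that is not contracted by the map has positive $H$-degree.

\item[(A5)] \emph{Bishop discs} \cite[Ch.~VI]{BER}. Let $O\subset\C^n$ be a real analytic CR submanifold, $p\in O$ and $\xi\in T_p^{1,0}O$. For small $\epsilon$ there are holomorphic discs $\Delta_\epsilon$, of class $C^1$ up to the boundary and with boundary in $O$, such that $\Delta_\epsilon(t)=p+\epsilon t\xi+o(\epsilon)$ uniformly for $|t|\le1$.

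\item[(A6)] \emph{Subanalytic integrals} \cite{CM,DMM}. A parametric integral of a globally subanalytic function is a finite sum of products of globally subanalytic functions and their logarithms. It is thus definable in the o-minimal structure $\R_{\rm an,exp}$. A bounded definable function of one variable has a limit at infinity.

\item[(A7)] \emph{Limits of thresholds} \cite{dFM,Kol}. A limit of log canonical thresholds of ideals on smooth varieties of a fixed dimension is rational.
\end{enumerate}

\end{document}
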